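\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[square]{natbib}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cc}{\mathbf c}
\newcommand{\U}{\mathsf U}
\newcommand{\one}{\mathbf 1}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\title[Sharp creep law]{Sharp creep law for random walks in a tilted fractional Brownian potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

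\begin{document}

\begin{abstract}
In a rough random landscape, the linear response described by the Einstein relation is expected to give way to creep: the velocity should be smaller than every power of the force. We prove the creep law, with its exact constant, for the random walk in a fractional Brownian potential in every dimension $d\ge2$. If the Hurst index satisfies $H<1/2$, then every force $\lambda>0$ produces a deterministic speed $v(\lambda)>0$, and $\lambda^{2H/(1-2H)}\log v(\lambda)\to-\kappa$ as $\lambda\downarrow0$. The constant $\kappa$ is the value of a shape optimization problem and is strictly smaller than in one dimension. If $H>1/2$, the speed along the force is zero for every $\lambda$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec.intro}

In a bounded random potential with short-range correlations, a weak force $\lambda$ produces a velocity proportional to $\lambda$, and the coefficient is the diffusivity of the unforced particle. This is the \emph{Einstein relation}, proved by \citet*{GMP} and made quantitative by \citet{BX}. In a glassy medium, the barriers grow with the length scale. The diffusivity then vanishes, and linear response no longer determines the size of the velocity. The physics literature predicts instead a \emph{creep law} of the form $v\approx\exp(-\kappa\lambda^{-\mu})$. For a particle on the line, this can be read off from an explicit formula for the velocity. No such formula is available when the particle can go around obstacles. We prove the creep law in all dimensions $d\ge2$ and identify both $\mu$ and $\kappa$ (Theorem~\ref{t.main}).

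\subsection{Setting}

Fix $d\ge2$, $H\in(0,1)$ and an inverse temperature $\gamma>0$. Let $h$ be the fractional Brownian field on $\R^d$, that is, the continuous centered Gaussian field with
\[
 h(0)=0,\qquad \E\bigl[(h(x)-h(y))^2\bigr]=|x-y|^{2H}\,.
\]
For a force $\lambda>0$ in the direction $e_1$, give each nearest-neighbor edge of $\Z^d$ the conductance
\begin{equation}\label{eq.model}
 \cc(x,y)\coloneqq e^{(\U(x)+\U(y))/2},\qquad \U(x)\coloneqq2\gamma h(x)+2\lambda x_1\,.
\end{equation}
Let $\pi(x)\coloneqq\sum_{y\sim x}\cc(x,y)$, and let $(X_t)_{t\in\mathbb N}$ be the reversible walk that steps from $x$ to $y$ with probability $\cc(x,y)/\pi(x)$. The energy is $-\U$, so the walk prefers large values of $\U$. We write $P_x^h$ for the quenched law, and $\P$ for the joint law of the field and the walk started at the origin. Set
\[
 T_n\coloneqq\inf\{t\ge0:X_t\cdot e_1=n\}\,.
\]
The transition probabilities depend only on the increments of $h$ and are therefore stationary. They are not uniformly elliptic, and the correlations of the increments decay only like $|x|^{2H-2}$.

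\subsection{Main results}

The first result constructs the velocity.

\begin{theorem}\label{t.lln}
Let $H<1/2$ and $\lambda>0$. There is a deterministic $v(\lambda)\in(0,1]$ such that $X_t/t\to v(\lambda)e_1$ almost surely and $T_n/n\to1/v(\lambda)$ in $L^1(\P)$.
\end{theorem}

A \emph{barrier} is a subset of $\R^d$ made of two parts: a compact connected set that meets every path from the origin to infinity, and a half-line $\{p-se_1:s\ge0\}$ issued from one of its points. For a probability measure $\mu$ on $\R^d$ with a finite first moment, let
\[
 \Phi(\mu)\coloneqq2\gamma^2\int|p|^{2H}d\mu(p)-\gamma^2\iint|p-q|^{2H}d\mu(p)\,d\mu(q)-2\int p_1\,d\mu(p)\,,
\]
and define
\begin{equation}\label{eq.kappa}
 \kappa\coloneqq\sup_{\cS\text{ barrier}}\ \inf_{\mu:\ \mu(\cS)=1}\Phi(\mu)\,.
\end{equation}

\begin{theorem}\label{t.main}
Let $d\ge2$ and $H<1/2$. Then
\begin{equation}\label{eq.creep}
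 \lim_{\lambda\downarrow0}\lambda^{\frac{2H}{1-2H}}\log v(\lambda)=-\kappa\,.
\end{equation}
Moreover, $0<\kappa<\kappa_1\coloneqq\sup_{s>0}(2\gamma^2s^{2H}-2s)$.
\end{theorem}

The number $\kappa_1$ is the creep constant of the walk on $\Z$. Thus the extra dimensions lower the constant but leave the exponent unchanged. By dilation, $\kappa$ is $\gamma^{2/(1-2H)}$ times a function of $(d,H)$; we do not have a closed form for this function.

The threshold $1/2$ in these theorems cannot be raised.

\begin{theorem}\label{t.pinned}
Let $H>1/2$ and $\lambda>0$. Then $X_t\cdot e_1/t\to0$ almost surely.
\end{theorem}

We do not treat the borderline case $H=1/2$.

\subsection{Proof strategy}

Over a distance $\ell$, the force contributes $\lambda\ell$ to $\U$ and the field typically contributes $\ell^H$. Balancing the two, in analogy with the critical length scale of \citet{BX}, gives barriers of height $\lambda^{-H/(1-H)}$. The velocity is governed by much rarer ones. A trap of size $\ell$ and depth $\lambda\ell$ has probability $\exp(-C\lambda^2\ell^{2-2H})$, and its cost matches its depth when $\ell$ is of order
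\begin{equation}\label{eq.scales}
 r\coloneqq\lambda^{-\frac1{1-2H}}\,,\qquad\text{at which scale}\qquad N\coloneqq\lambda r=r^{2H}=\lambda^{-\frac{2H}{1-2H}}\,.
\end{equation}
The field $N^{-1}h(r\,\cdot)$ has the law of $N^{-1/2}h$, so these traps obey a Gaussian large deviation principle at speed $N$. The main difficulty is to decide which of them the walk enters.

\subsubsection{The environment along the path}

A Hardy inequality in the direction of the force shows that the walk visits, on average, at most $ne^{\sqrt N}$ distinct sites before $T_n$. A decomposition of $h$ into finite-range fields shows that a local event is at most polynomially more frequent along the path than in the bulk. Both losses are negligible at speed $N$.

\subsubsection{The upper bound on the crossing time}

The expected time spent at $x$ is $\pi(x)$ times a Green function. By the maximum principle, a large value of the Green function at $x$ propagates along a path to the source. This path cannot meet a region from which the walk escapes easily. In the limit it produces a barrier around $x$ on which $\U$ is low. The half-line in the definition of a barrier is what remains of the requirement that the trap be reachable.

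\subsubsection{The lower bound on the crossing time}

At scale $r$ the conductances vary by stretched-exponential factors, and we have no Harnack inequality to show that the walk enters a given trap. Forcing it along a prescribed path would cost $e^{-Cr}$, which is far smaller than $e^{-N}$. We therefore run the walk \emph{out} of the trap and choose a likely exit point. We then alter the field to build a channel, of width $\delta r$, from that point to the position of the incoming walk. The channel follows a level set of the macroscopic potential, so its walls need only have height of order $\delta N$. Its Gaussian cost is of order
\[
 \delta^{-1}\cdot\frac{(\delta N)^2}{(\delta r)^{2H}}=\delta^{1-2H}N\,,
\]
which is negligible as $\delta\downarrow0$. Reversibility turns the exit route into an entrance.

\subsection{Background}

For diffusions with bounded coefficients and a finite range of dependence, the velocity is constructed by regeneration \citep{Shen}. Its behavior at small force is the subject of \citet{GMP} and \citet{BX}. We take limits in the same order as they do: first $t\to\infty$, then $\lambda\downarrow0$.

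In one dimension, the creep law for a particle in a correlated Gaussian potential was derived from the exact velocity formula by \citet{LV} and \citet{Scheidl}; see also \citet{GB}. \citet{Horner} studied drift, creep and pinning in a mean-field version. In finite dimensions $d\ge2$, the response to a force was left open in the review of \citet{BG}, as is pointed out by \citet{MG}, who study the planar case $H=1/2$ numerically. To our knowledge, neither the existence of the velocity nor the creep exponent had been proved for $d\ge2$. The unforced motion is better understood: see \citet{Durrett} and \citet{Mathieu} for self-similar potentials, and \citet*{BDG} and \citet*{ABK} for log-correlated ones.

Laws of large numbers in dependent environments were proved by \citet{CZ} and \citet{RA}, under strong mixing and ballisticity hypotheses. Our proof of Theorem~\ref{t.lln} uses the idea of repeated coupling attempts from the theory of chains with infinite memory \citep{Berbee}. The use of spectral bounds to prove directional transience of a biased reversible walk follows \citet{Sznitman}.

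\subsection{Outline of the paper}

Section~\ref{sec.prelim} collects Gaussian and electrical facts and gives a dual formula for $\kappa$. Section~\ref{sec.path} controls the environment along the path. Sections~\ref{sec.upper} and~\ref{sec.lower} prove the two bounds in \eqref{eq.creep}, using Theorem~\ref{t.lln}. Section~\ref{sec.proofs} concludes the proofs of the three theorems. The proof of Theorem~\ref{t.lln} does not use Sections~\ref{sec.upper} and~\ref{sec.lower}; it rests on a coupling estimate proved in Section~\ref{sec.memory}.

\section{Notation and preliminaries}\label{sec.prelim}

\subsection{Notation}

We write $B(x,R)\coloneqq x+[-R,R]^d$ and $B(R)\coloneqq B(0,R)$. A \emph{site} is a point of $\Z^d$. For a random field, $\nabla$ denotes the collection of increments along the edges at a site. Dyadic numbers are elements of $\{1,2,4,\dots\}$. Events indexed by $t$ have \emph{overwhelming probability} if their complements have probability $O(t^{-p})$ for every $p$.

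Constants $c,C$ may depend on $(d,H,\gamma)$. In Lemma~\ref{lem.spectral} and its consequences \eqref{eq.ballistic}--\eqref{eq.sumW}, in the proofs of Theorems~\ref{t.lln} and~\ref{t.pinned}, and in Section~\ref{sec.memory}, the force is fixed and they may also depend on $\lambda$. For a function $f$ on $\R^d$, the macroscopic analogue of $\U$ is
\[
 U_f(p)\coloneqq2\gamma f(p)+2p_1\,.
\]

\subsection{The Gaussian field}

Let $\mathsf k$ be a nonzero smooth radial positive-definite function supported in the open unit ball. By scaling, it can be normalized so that
\[
 2\int_0^\infty\bigl(\mathsf k(0)-\mathsf k(x/s)\bigr)s^{2H-1}ds=|x|^{2H}\,.
\]
For dyadic $S$, let $\xi_S$ be independent stationary centered Gaussian fields with covariances $\int_{S/2}^S\mathsf k(x/s)s^{2H-1}ds$, where the integral starts at $0$ when $S=1$. We realize $h$ as
\[
 h=\sum_S\bigl(\xi_S-\xi_S(0)\bigr),\qquad\text{and set}\qquad h_R\coloneqq\sum_{S\le R}\xi_S\,.
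\]
The field $\xi_S$ has range of dependence at most $S$, and
\begin{equation}\label{eq.variances}
 \E[h_S(x)^2]\le CS^{2H},\qquad\E|\nabla\xi_S(x)|^2\le CS^{2H-2}\,.
\end{equation}

The Cameron--Martin space $\cH$ of $h$ is the completion of $\{f-f(0):f\in C_c^\infty(\R^d)\}$ for the norm $\|f\|^2=c_{d,H}\int|k|^{d+2H}|\hat f(k)|^2dk$. This norm ignores additive constants, is invariant under translations, and satisfies
\begin{equation}\label{eq.holder}
 |f(p)-f(q)|\le\|f\|\,|p-q|^H,\qquad\|f(\cdot/s)\|=s^{-H}\|f\|\,.
\end{equation}
Suppose that the derivatives of $w$ of each order $k\le d$ are bounded by $As^{-k}$, and that the support of $w$ has volume at most $Js^d$. Interpolation between Sobolev norms gives
\begin{equation}\label{eq.bump}
 \|w\|\le CAJ^{1/2}s^{-H}\,.
\end{equation}

\begin{lemma}[Cost of a shift]\label{lem.shift}
Let $\phi\in\cH$, and let $\cG$ be generated by the values of $h$ on a set where $\phi$ vanishes. For every measurable set $E$ of fields and every $k>1$,
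\[
 \P(h-\phi\in E\mid\cG)\ge\P(h\in E\mid\cG)^k\exp\Bigl(-\frac{k}{2(k-1)}\|\phi\|^2\Bigr)\,.
\]
\end{lemma}

\begin{proof}
The law of $h-\phi$ has density $\exp(-I-\|\phi\|^2/2)$, where $I$ is the Gaussian linear functional with $\E[Ih(x)]=\phi(x)$. Its variance is $\|\phi\|^2$ and it is independent of $\cG$. Apply H\"older's inequality conditionally on $\cG$.
\end{proof}

We also use the Laplace principle. If $\Psi$ is a Lipschitz function on $C(B(K))$, then
\begin{equation}\label{eq.laplace}
 \lim_{N\to\infty}\frac1N\log\E\bigl[e^{N\Psi(N^{-1/2}h)}\bigr]=\sup_{f\in\cH}\Bigl(\Psi(f)-\tfrac12\|f\|^2\Bigr)\,.
\end{equation}
This is the large deviation principle for Gaussian measures \citep[Chapter~4]{Ledoux} combined with Varadhan's lemma \citep[Theorem~4.3.1]{DZ}.

\subsection{Electrical networks}

We refer to \citet[Chapter~2]{LP} for the following facts. The Dirichlet energy is $\mathcal E(f)\coloneqq\sum_{\{x,y\}}\cc(x,y)(f(x)-f(y))^2$. Let $\pi(x)g(y,x)$ be the expected number of visits to $x$ under $P_y^h$. The Green function $g$ is symmetric, and
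\[
 g(y,x)=P_x^h(\text{the walk hits }y)\,g(y,y)\,.
\]
The same holds for the walk killed outside a set. The number $g(x,x)$ is the effective resistance from $x$ to infinity, so it is at most $\sum_e1/\cc(e)$ along any path from $x$ to infinity.

\subsection{The variational constant}

\begin{lemma}\label{lem.dual}
Let $H<1/2$. Then $0<\kappa<\kappa_1$, and
\begin{equation}\label{eq.dual}
 \kappa=\sup_{\cS\text{ barrier}}\ \sup_{f\in\cH}\Bigl(-\sup_{\cS}U_f-\tfrac12\|f\|^2\Bigr)\,.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1.} We prove \eqref{eq.dual}. Fix $\cS$ and write $h(\mu)\coloneqq\int h\,d\mu$, so that
\[
 \Phi(\mu)=2\gamma^2\Var h(\mu)-2\int p_1\,d\mu\,.
\]
Since $|\int f\,d\mu|\le\|f\|(\Var h(\mu))^{1/2}$, the expression in parentheses in \eqref{eq.dual} is at most $\Phi(\mu)$ for every $\mu$ on $\cS$.

Conversely, $-p_1\ge|p|-C$ on $\cS$, so a minimizing sequence for $\Phi$ has bounded first moments. Since $2H<1$, a weak limit point $\mu$ is a minimizer. Let $f(p)\coloneqq-2\gamma\E[h(p)h(\mu)]$, for which $\|f\|^2=4\gamma^2\Var h(\mu)$. Differentiating $\Phi((1-t)\mu+t\delta_p)$ at $t=0$ gives, for every $p\in\cS$,
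\[
 -U_f(p)\ge4\gamma^2\Var h(\mu)-2\int q_1\,d\mu(q)=\Phi(\mu)+\tfrac12\|f\|^2\,.
\]

\emph{Step 2.} We prove $\kappa>0$. Let $\cS$ consist of the sphere of radius $s$ and the half-line issued from $-se_1$. Take $f=b(\psi(\cdot/s)-1)$, where $\psi$ is smooth, supported in the unit ball, and $\psi(0)=1$. Then $\kappa\ge2\gamma b-2s-Cb^2s^{-2H}$. This is positive for $b=cs^{2H}$ and small $s$.

\emph{Step 3.} We prove $\kappa<\kappa_1$. Every barrier meets the two rays with directions $e_1\cos\theta\pm e_2\sin\theta$, say at distances $s_+$ and $s_-$ from the origin. These two points are at distance at least $(s_++s_-)\sin\theta$ from each other. Giving each of them mass $1/2$, we obtain
\[
 \kappa\le\sup_{s\ge0}\Bigl(2\gamma^2\bigl(1-\tfrac14(\sin\theta)^{2H}\bigr)s^{2H}-2s\cos\theta\Bigr)\le\kappa_1-c\theta^{2H}+C\theta^2
\]
for small $\theta>0$. The right side is then less than $\kappa_1$.
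\end{proof}

\section{The environment along the path}\label{sec.path}

This section proves the a priori estimates used throughout the paper. Subsection~\ref{ss.spectral} bounds the progress of the walk from below, and Subsection~\ref{ss.exploration} bounds the frequency of local events along its range.

\subsection{A spectral estimate}\label{ss.spectral}

Let $\cc_j(x)\coloneqq\cc(x+je_1,x+(j+1)e_1)$, and define
\[
 Z(x)\coloneqq\pi(x)\sum_{j\ge0}\frac{e^{\lambda j}}{\cc_j(x)},\qquad W(x)\coloneqq\frac{1-e^{-\lambda}}{Z(x)}\,.
\]
These fields are stationary, $1\le Z<\infty$, and $\pi(x)g(x,x)\le Z(x)$.

\begin{lemma}\label{lem.spectral}
Let $H<\theta<1$ and $\lambda>0$. With overwhelming probability in $t$,
\begin{equation}\label{eq.spectral}
 \lambda X_t\cdot e_1\ge\sum_{i<t}W(X_i)-t^\theta\,.
\end{equation}
\end{lemma}

\begin{proof}
For finitely supported $f$, the Cauchy--Schwarz inequality gives
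\[
 \frac{\pi(x)f(x)^2}{Z(x)}\le\sum_{j\ge0}e^{-\lambda j}\cc_j(x)\bigl(f(x+(j+1)e_1)-f(x+je_1)\bigr)^2\,.
\]
Summing over $x$ yields $\sum\pi Wf^2\le\mathcal E(f)$. If $\mathsf P$ is the transition operator, then
\[
 |(f,\mathsf Pf)_\pi|\le(|f|,\mathsf P|f|)_\pi\le\sum\pi e^{-W}f^2\,.
\]
Hence the self-adjoint operator $e^{W/2}\mathsf Pe^{W/2}$ is a contraction of $\ell^2(\pi)$. Taking a matrix element of its $t$-th power,
\[
 E_0^h\Bigl[e^{\sum_{i<t}W(X_i)};\,X_t=y\Bigr]\le C\Bigl(\frac{\pi(y)}{\pi(0)}\Bigr)^{1/2}\le C\exp\Bigl(\lambda y_1+C\max_{B(t+1)\cap\Z^d}|h|\Bigr)\,.
\]
The last maximum is at most $t^{(H+\theta)/2}$ with overwhelming probability. Multiply by $e^{-\lambda y_1}$, sum over $y\in B(t)$, and apply Markov's inequality.
\end{proof}

We record three consequences for $H<1/2$ and fixed $\lambda$. By Minkowski's inequality,
\[
 \|Z(0)\|_{L^p}\le C\sum_j\exp\bigl(-\lambda j+Cp(1+j)^{2H}\bigr)<\infty\,.
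\]
So for each $\eps>0$, the maximum of $Z$ on $B(t)$ is at most $t^{\eps/2}$ with overwhelming probability. Taking $\theta=1/2$ in \eqref{eq.spectral} shows that
\begin{equation}\label{eq.ballistic}
 X_t\cdot e_1\ge t^{1-\eps}\quad\text{with overwhelming probability in }t\,.
\end{equation}
In particular, $\|T_n\|_{L^p}\le C_{p,\eps}n^{1+\eps}$. Next, apply the Markov property at time $i$, stationarity, and a union bound over the possible values of $X_i$. With overwhelming probability in $n$,
\begin{equation}\label{eq.uniform}
 (X_{i+t}-X_i)\cdot e_1\ge n^{-\eps}t-n^\eps\qquad\text{for all }0\le i,t\le n^4\,.
\end{equation}
Here the case $t\le n^\eps/2$ is trivial. Finally, since $T_n\ge n$, applying \eqref{eq.spectral} for all $t\ge n$ gives
\begin{equation}\label{eq.sumW}
 \E\sum_{i<T_n}W(X_i)\le\lambda n+o(n)\,.
\end{equation}

\subsection{Local events along the range}\label{ss.exploration}

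Let $\tau$ be a positive integer or, if $H<1/2$, one of the times $T_n$. Let $\cR\coloneqq\{X_i:i<\tau\}$. For a function $F\ge0$ of the fields $(\xi_S)$, write $F(x)$ for its translate to $x$, and set
\[
 \langle F\rangle_R\coloneqq\frac1{\E|\cR|}\,\E\sum_{x:\,B(x,R)\cap\cR\ne\emptyset}F(x)\,.
\]
This is increasing in $R$, and $\langle\cdot\rangle_0$ is the expectation for a probability measure. For dyadic $R$, we call $F$ \emph{$R$-local} if it depends only on the values $\xi_S(z)$ with $S\le R$ and $z\in B(2R)$.

\begin{lemma}\label{lem.exploration}
If $F$ is $R$-local, then $\langle F\rangle_R\le CR^d\,\E F$.
\end{lemma}

\begin{proof}
The quenched probability that $\cR$ meets $B(x,4R)$ depends only on the transition probabilities out of sites outside this cube. It is therefore independent of $F(x)$. The expected number of sites $x$ for which $\cR$ meets $B(x,4R)$ is at most $CR^d\,\E|\cR|$.
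\end{proof}

For dyadic $R$ and $u\ge1$, let $G(R,u)$ be the event that
\[
 |h_S(z)|+S|\nabla\xi_S(z)|\le uS^H\log(2+S/R)
\]
for every dyadic $S$ and every site $z\in B(R\vee S)$. The condition for one value of $S$ is $(R\vee S)$-local. Applying \eqref{eq.variances} and Lemma~\ref{lem.exploration} to each $S$ and summing, we get
\begin{equation}\label{eq.Gc}
 \langle\one_{G(R,u)^c}\rangle_R\le CR^{2d+1}e^{-cu^2}\,.
\end{equation}
On $G(R,u)$, splitting the sum over scales at $S\approx|z|$ gives
\begin{equation}\label{eq.onG}
 |h(z)|\le Cu|z|^H\log(2+|z|/R)\qquad(z\in\Z^d)\,,
\end{equation}
and, at the sites of $B(R)$,
\begin{equation}\label{eq.onG2}
 |\nabla h|\le Cu,\qquad|\nabla(h-h_R)|\le CuR^{H-1}\,.
\end{equation}
Call a site $y$ \emph{$(u,\ell)$-regular} if $|h(x)-h(x')|\le u|x-x'|^H$ for all sites $x,x'\in B(y,\ell)$. By \eqref{eq.Gc} and \eqref{eq.onG}, applied at each $x\in B(y,\ell)$, we have for $\ell\ge1$
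\begin{equation}\label{eq.regular}
 \E\#\{y\in\cR:y\text{ is not $(u,\ell)$-regular}\}\le C\ell^Ce^{-cu^2}\,\E|\cR|\,.
\end{equation}
The constants in this subsection do not depend on $\lambda$ or $\tau$.

\begin{proposition}[Size of the range]\label{pro.range}
Let $H<1/2$ and $\tau=T_n$. For all small $\lambda$, and all $n$ large enough depending on $\lambda$,
\[
 \E|\cR|\le ne^{\sqrt N},\qquad\langle Z^2\rangle_0\le e^{CN}\,.
\]
\end{proposition}

\begin{proof}
Suppose that $R\ge(u/\lambda)^2$. On $G(R,u)$, the bound \eqref{eq.onG} gives
\begin{equation}\label{eq.Zbound}
 Z(0)\le C\sum_{j\ge0}e^{-\lambda j+Cu(1+j)^H\log(2+j/R)}\le\frac C\lambda\exp\Bigl(CN\bigl(u/\sqrt N\bigr)^{\frac1{1-H}}\Bigr)\,.
\end{equation}
Take $R$ of order $(u/\lambda)^2$. For $u\ge\log N$, the right side of \eqref{eq.Gc} is then at most $e^{-cu^2}$. Since $1/(1-H)<2$, summing over integers $u$ proves the second bound.

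For $u=\log N$, the right side of \eqref{eq.Zbound} is $e^{o(\sqrt N)}$. Hence $\langle W\rangle_0\ge e^{-o(\sqrt N)}$. The first bound follows from \eqref{eq.sumW}, whose left side is at least $\langle W\rangle_0\,\E|\cR|$.
\end{proof}

\section{Upper bound on the crossing time}\label{sec.upper}

Throughout this section $H<1/2$. We bound the time spent at a site by a functional of the rescaled field in a cube, and then let the cube grow.

\subsection{A finite-volume functional}

For $f\in C(B(K))$ and $a\in\R$, let $\Omega_a(f)$ be the connected component of $B(K)\cap\{U_f>a\}$ that contains $Ke_1$. It is empty if $U_f(Ke_1)\le a$. Define
\[
 \Psi_K(f)\coloneqq\sup\bigl\{-a:\text{some path in $B(K)$ from $0$ to $\partial B(K)$ avoids }\Omega_a(f)\bigr\}\,.
\]
This functional is $2\gamma$-Lipschitz in the supremum norm, and $\Psi_K(0)=0$. Set
\[
 \kappa(K)\coloneqq\sup_{f\in\cH}\Bigl(\Psi_K(f)-\tfrac12\|f\|^2\Bigr)\ge0\,.
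\]

\begin{lemma}\label{lem.limitK}
We have $\limsup_{K\to\infty}\kappa(K)\le\kappa$.
\end{lemma}

\begin{proof}
\emph{Step 1.} We extract a limit. Choose $f_K$ within $1/K$ of the supremum. Looking along the segment $[0,Ke_1]$ and using \eqref{eq.holder},
\[
 \Psi_K(f_K)\le-\min_{0\le s\le K}U_{f_K}(se_1)\le C\|f_K\|^{1/(1-H)}\,.
\]
Thus $\|f_K\|\le M$ for some $M$ independent of $K$. Pass to a subsequence realizing the upper limit, along which $f_K\to f$ weakly in $\cH$ and $\Psi_K(f_K)\to\psi$. By \eqref{eq.holder}, the convergence of $f_K$ is locally uniform. Fix $\eta>0$ and set $a\coloneqq-\psi+\eta$. Since $\|f\|\le\liminf\|f_K\|$, Lemma~\ref{lem.dual} reduces the claim to finding a barrier on which $U_f\le a+3\eta$.

\emph{Step 2.} We choose a fixed cube. Call the faces $\{p_1=\ell\}$ and $\{p_1=-\ell\}$ of $B(\ell)$ its front and back, and call the other faces lateral. Take $\ell>|a|+3\eta$ so large that
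\begin{align}
 2\gamma M|p|^H&\le|p_1|&&\text{if }|p_1|\ge\ell\ge\max_{j\ge2}|p_j|\,,\label{eq.ends}\\
 2\gamma|f(p+se_1)-f(p)|&\le\eta+|s|&&\text{if $p$ is on a lateral face and }s\in\R\,.\label{eq.sides}
\end{align}
To obtain \eqref{eq.sides}, approximate $f$ in $\cH$ by a function that is constant outside a compact set, and apply \eqref{eq.holder} to the difference.

Let $O$ be the union of the components of $B(\ell)\cap\{U_f>a+2\eta\}$ that meet $\partial B(\ell)$. By \eqref{eq.ends}, it does not meet the back. By \eqref{eq.sides}, each point of $O$ is joined to the front by a path in $B(\ell)$ on which $U_f>a+\eta$. By \eqref{eq.ends} again, $U_{f_K}\ge\ell$ on the front and on the segment $[\ell e_1,Ke_1]$. Therefore $O\subseteq\Omega_a(f_K)$ for large $K$.

\emph{Step 3.} We construct the barrier. For large $K$ we have $\Psi_K(f_K)>-a$, so some path in $B(\ell)\setminus O$ joins the origin to a point $p\in\partial B(\ell)$. Let $\mathcal K$ be the component of $B(\ell)\setminus O$ containing this path. A point of $\mathcal K$ at which $U_f>a+2\eta$ belongs to a component of $\{U_f>a+2\eta\}$ interior to the cube, and this component is contained in $\mathcal K$. Hence $U_f\le a+2\eta$ on $\partial\mathcal K$.

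Let $\cS_0\subseteq\partial\mathcal K$ be the boundary of the unbounded component of $\R^d\setminus\mathcal K$. It is connected, because a complementary component of a compact connected subset of $\R^d$, $d\ge2$, has a connected boundary \citep[\S57]{Kuratowski}. It contains $p$ and meets every path from the origin to infinity. The point $p$ is not on the front, so \eqref{eq.ends} or \eqref{eq.sides} gives $U_f\le a+3\eta$ on $\{p-se_1:s\ge0\}$. This half-line and $\cS_0$ form the required barrier.
\end{proof}

\subsection{The time spent at a site}

\begin{proposition}\label{pro.upper}
We have $\limsup_{\lambda\downarrow0}N^{-1}\log(1/v(\lambda))\le\kappa$.
\end{proposition}

\begin{proof}
Let $\tau=T_n$, let $R$ be a dyadic number in $[r^5,2r^5)$, and let $G\coloneqq G(R,u)$ with $u=A\sqrt N$. By Proposition~\ref{pro.range}, \eqref{eq.Gc} and the Cauchy--Schwarz inequality, we can fix the constant $A$ so that $\langle Z\one_{G^c}\rangle_0\le1$. Fix $\eps>0$ and a large $K$. All estimates below hold for $\lambda$ small enough depending on $\eps$ and $K$.

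\emph{Step 1.} We bound the Green function on $G$. Let $\tilde h_R$ be the multilinear interpolation of the values of $h_R$ at sites, and set
\[
 \phi(p)\coloneqq N^{-1}\bigl(\tilde h_R(rp)-h_R(0)\bigr)\quad(p\in B(K)),\qquad Y\coloneqq\sup_{y\notin B(Kr)}\pi(0)g(y,0)\,.
\]
We claim that
\begin{equation}\label{eq.Y}
 Y\one_G\le F\coloneqq\min\Bigl\{e^{CN},\,e^{2\eps N}\bigl(1+e^{N\Psi_K(\phi)}\bigr)\Bigr\}\,.
\end{equation}
The first bound follows from $Y\le Z(0)$ and \eqref{eq.Zbound}.

For the second, fix $y\notin B(Kr)$. By the maximum principle, every component of a positive superlevel set of a finite-volume Green function contains its pole. Exhausting $\Z^d$, we find a lattice path from $0$ to $y$ whose sites $z$ satisfy
\[
 g(z,z)\ge g(y,z)\ge\tfrac12g(y,0)\,.
\]
Let $a\coloneqq-\Psi_K(\phi)-\eps$. By the definition of $\Psi_K$, this path, viewed as a polygonal curve, meets $r\Omega_a(\phi)$. So one of its sites $z$ is joined to $\lfloor Kr\rfloor e_1$ by a self-avoiding lattice path that stays within bounded distance of $r\Omega_a(\phi)$. By \eqref{eq.onG2}, the field $h-h_R$ oscillates by at most one on the sites of $B(2Kr)$, and the edges of this second path have conductance at least $e^{Na-Cu}$. Continue it along the first axis. By \eqref{eq.onG}, $\cc_j(0)\ge e^{\lambda j}$ for $j\ge\lfloor Kr\rfloor$, provided $K$ is large in terms of $A$. Therefore
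\[
 g(z,z)\le(3Kr)^de^{-Na+Cu}+1\,.
\]
Since $\pi(0)\le e^{Cu}$ and $u=o(N)$, this proves \eqref{eq.Y}.

\emph{Step 2.} We estimate $\E F$. On $B(Kr)$, the Gaussian field $\tilde h_R-h_R(0)-h$ has bounded variance, and its supremum over each unit cube has bounded mean. By Gaussian concentration and a union bound, its supremum norm exceeds $\eps N$ with probability at most $e^{-c\eps^2N^2}$. Since $N^{-1}h(r\,\cdot)$ has the law of $N^{-1/2}h$, the Laplace principle \eqref{eq.laplace} gives
\[
 \E F\le e^{(\kappa(K)+C\eps)N}\,.
\]

\emph{Step 3.} We sum over sites. The sites of $B(Kr+1)$ contribute to $\E T_n$ an amount bounded in $n$. Let $x$ be any other site. By the strong Markov property, the quenched expected number of visits to $x$ before $T_n$ is at most each of
\[
 Z(x)\,P_0^h(x\in\cR)\qquad\text{and}\qquad Y(x)\,P_0^h\bigl(\cR\cap B(x,Kr+1)\ne\emptyset\bigr)\,.
\]
Use the second bound if the translate of $G$ to $x$ occurs, and the first otherwise. The function $F$ is $R$-local, so Lemma~\ref{lem.exploration} and Proposition~\ref{pro.range} give
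\[
 \E T_n\le O(1)+\bigl(1+\langle F\rangle_R\bigr)\E|\cR|\le O(1)+ne^{(\kappa(K)+C\eps)N}\,.
\]
Divide by $n$ and use Theorem~\ref{t.lln}. Then let $\lambda\downarrow0$, $\eps\downarrow0$ and $K\to\infty$, and apply Lemma~\ref{lem.limitK}.
\end{proof}

\section{Lower bound on the crossing time}\label{sec.lower}

Subsection~\ref{ss.channel} builds a channel along a given curve. Subsection~\ref{ss.geometry} finds curves along which the macroscopic potential is almost constant. Subsection~\ref{ss.plant} places a trap and a channel in the unexplored part of the environment.

\subsection{Channels}\label{ss.channel}

The next lemma is deterministic and holds for every $H\in(0,1)$. Let $\ell\ge2$ and $u\ge\max\{1,\lambda,\log\ell\}$, and set
\[
 b(s)\coloneqq us^H+\lambda s\,.
\]
Let $\Gamma$ be a curve in $B(\ell)$ and let $\varrho\colon\R^d\to[0,\ell]$ be $1$-Lipschitz. For a constant $c_0\in(0,1/100)$, define the neighborhoods
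\[
 \Gamma_k\coloneqq\{x\in\R^d:\dist(x,\Gamma)<kc_0\varrho(x)\}\,.
\]

\begin{lemma}[Construction of a channel]\label{lem.channel}
Consider a field for which $|\U(x)|\le C_0\,b(1+\varrho(x))$ at every site within distance $2$ of $\Gamma_5$. There are constants $C_k,C,j$, depending only on $(d,H,\gamma,c_0,C_0)$, and a smooth function $w$ which does not depend on the field, with the following properties. The function $w$ vanishes outside $\Gamma_5\cap\{\varrho>1\}$, and its derivatives of order $k\ge0$ are bounded by $C_kb(\varrho)\varrho^{-k}$. After $w$ is added to the field:
\begin{enumerate}
\item[(a)] The edges with exactly one endpoint in $\Gamma_3$ have total conductance at most $e^{Cu}$.
\item[(b)] If $p\in\Gamma$ and $\varrho(p)\ge j$, then every edge within distance $d$ of $p$ lies in $\Gamma_3$ and has conductance at least $e^{b(\varrho(p))}$.
\item[(c)] Let $\Gamma'$ be a subcurve on which $\varrho\ge j$, and let $x,x'$ be sites nearest to two of its points. The walk from $x$ hits $x'$ before leaving $\Gamma_3$ with probability at least $1/2$.
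\end{enumerate}
\end{lemma}

\begin{proof}
Take a Whitney partition of unity on $\{\varrho>0\}$, subordinate to balls of bounded overlap with centers $x_i$ and radii $c_0\varrho(x_i)/10$. Give the $i$-th function the coefficient $2Ab(\varrho(x_i))$ if $x_i\in\Gamma_{3/2}$, and the opposite coefficient if $x_i\in\Gamma_{9/2}\setminus\Gamma_{3/2}$. Omit all other functions, and those with $\varrho(x_i)\le2$. Let $w$ be the sum. Wherever $\varrho\ge3$,
\[
 w\ge Ab(\varrho)\ \text{ on }\Gamma_1,\qquad w\le-Ab(\varrho)\ \text{ on }\Gamma_4\setminus\Gamma_2\,.
\]
Fix $A$ large in terms of $C_0$ and $\gamma$. Then (b) holds for all large $j$.

If $\varrho$ exceeds a large constant on an edge in (a), then both endpoints lie in $\Gamma_4\setminus\Gamma_2$ and the conductance is at most one. Each remaining edge in (a) has conductance at most $e^{Cu}$. There are at most $C\ell^d\le e^{Cu}$ edges in all, which proves (a).

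For (c), let $\psi$ be the probability of leaving $\Gamma_3$ before hitting $x'$, as a function of the starting point. By the Dirichlet principle and (a), $\mathcal E(\psi)\le e^{Cu}$. By (b), the sites $x$ and $x'$ are joined by a path of resistance at most $C\ell^de^{-uj^H}$. Thus $\psi(x)^2\le C\ell^de^{Cu-uj^H}\le1/4$ once $j$ is large.
\end{proof}

\subsection{Level sets of a near-optimal trap}\label{ss.geometry}

For the rest of this section $H<1/2$. Let $\Pi\coloneqq\{p:p_1+p_2>0\}$.

\begin{lemma}\label{lem.geometry}
Let $\eps>0$. There exist $f\in C_c^\infty(\Pi)$, a closed cube $Q\subset\Pi$, a point $p_*$ and constants $c,C>0$ such that
\begin{equation}\label{eq.nearopt}
 U_f(p_*)-\tfrac12\|f\|^2>\kappa-\eps
\end{equation}
and the following holds for all small $\delta>0$. There is a compact set $D\subseteq Q$, with $p_*$ in its interior, such that each $z\in\partial D$ is joined to the origin by a curve of length at most $C$ whose points $p$ satisfy
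\begin{equation}\label{eq.curve}
 |U_f(p)|\le C\delta,\qquad\dist(p,D\cup\Pi^c)\ge c\min\{\delta,|p-z|,|p|\}\,.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1.} We choose the trap. For a barrier $\cS$, the map $f\mapsto\sup_\cS U_f$ is continuous on $\cH$, by \eqref{eq.holder}. By Lemma~\ref{lem.dual} and density, there are a barrier $\cS$ and $f\in C_c^\infty(\R^d)$ such that $U\coloneqq U_f$ satisfies
\[
 U(0)-\sup_\cS U-\tfrac12\|f\|^2>\kappa-\eps\,.
\]
After a small compactly supported perturbation, $U$ has finitely many critical points, all nondegenerate.

For a regular value $t$, the set $\{U=t\}$ is a smooth hypersurface which coincides with a hyperplane outside a compact set. It has exactly one unbounded component $\Sigma_t$. (For $d=2$, a noncompact component has two ends, and there are only two.) This component separates $\R^d$ into an \emph{upstream} side, containing $-se_1$ for large $s$, and a \emph{downstream} side. The gradient of $U$ on $\Sigma_t$ points downstream, and $\Sigma_t$ is upstream of $\Sigma_{t'}$ when $t<t'$.

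If $t>\sup_\cS U$, then $\cS$ is upstream of $\Sigma_t$, since it is connected, avoids $\Sigma_t$ and contains a half-line in the direction $-e_1$. Every point that is not upstream can be joined to infinity without meeting $\cS$. Hence the origin is upstream. Let $a$ be the infimum of the regular values $t$ for which the origin is upstream of $\Sigma_t$. We have shown that $a\le\sup_\cS U$, and clearly $a>-\infty$.

Now translate $f$ by $p_*\coloneqq-\frac a2e_1+Ke_2$. Then \eqref{eq.nearopt} holds, and $p_*$ lies strictly between $\Sigma_{-\delta}$ and $\Sigma_\delta$ for all small $\delta$. Choose $k$ such that the interior of $Q\coloneqq B(Ke_2,k)$ contains $p_*$ and the support of $f$. This choice does not depend on $K$, and we take $K=10k$. Let $D$ be the closed part of $Q$ between $\Sigma_{-\delta}$ and $\Sigma_\delta$.

\emph{Step 2.} We record two uniform properties of $\Sigma_{\pm\delta}$. By the Morse lemma, $B(Ke_2,2k)$ is covered by finitely many small charts, each a ball in which $U$ is an affine function or a constant plus a nondegenerate quadratic form. In each chart, every regular level set has at most two components, of bounded intrinsic diameter. The set $\Sigma_{\pm\delta}\cap B(Ke_2,2k)$ is connected. Therefore any two of its points are joined by a path in $\Sigma_{\pm\delta}\cap B(Ke_2,3k)$ of length at most $C$, independently of $\delta$.

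Next, for small $\delta$, the levels $\pm\delta$ are at distance at least $\delta$ from all critical values. Nondegeneracy gives $|\nabla U|\ge c\sqrt\delta$ on $\Sigma_{\pm\delta}$. Since the second derivatives of $U$ are bounded, each point of $\Sigma_\delta$ is touched by an open ball of radius $c\sqrt\delta$ lying downstream. Likewise, each point of $\Sigma_{-\delta}$ is touched by such a ball lying upstream. These balls avoid $D$. Consequently, pushing a path in $\Sigma_{\pm\delta}$ by a distance $\delta$ along the normal pointing away from $D$ at most doubles its length and leaves it at distance at least $\delta$ from $D$.

\emph{Step 3.} We construct the curve. If $z\in\Sigma_{\pm\delta}$, move a distance $\delta$ along this normal. Follow a pushed path to within distance $2\delta$ of $8ke_2$, go straight to that point, and finish along the segment from $8ke_2$ to the origin. On this last segment $U=0$.

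Otherwise $z\in\partial Q$ and $|z_1|\le\delta/2$. Move a distance $\delta$ along an outer normal of $Q$, then parallel to $e_1$ until $p_1=3\delta/2$, and continue as in the first case. In both cases \eqref{eq.curve} holds.
\end{proof}

\subsection{Placing the trap}\label{ss.plant}

We work at record times in the direction $e_1+e_2$. The half-space beyond such a record is unexplored, and it contains a large cube whose center has the same first coordinate as the walk.

\begin{proposition}\label{pro.lower}
We have $\liminf_{\lambda\downarrow0}N^{-1}\log(1/v(\lambda))\ge\kappa$.
\end{proposition}

\begin{proof}
Fix $\eps>0$ and the objects of Lemma~\ref{lem.geometry}. Fix $\chi\in C_c^\infty(\Pi)$ equal to one on a neighborhood of $Q$. Constants may depend on these objects but not on $\delta$. Fix $C_1$ such that $B(C_1/2)$ contains the support of $\chi$ and all the curves of the lemma. Let $\delta$ be small, let $k>1$, and set
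\[
 u\coloneqq\sqrt N/(\log N)^2\,.
\]
Then $ur^H=o(N)$ and $u\log r=o(\sqrt N)$. We say \emph{regular} for $(u,C_1r)$-regular. Asymptotic notation refers to $\lambda\downarrow0$ with $\delta$ and $k$ fixed.

\emph{Step 1.} We modify a field $h$ for which the origin is regular. First add $Nf(\cdot/r)$. Start the walk at a site $x_*$ nearest to $rp_*$, and stop it when it first comes within distance one of $r\partial D$. There is a site $\hat z$ at which it stops with probability at least $cr^{-d}$; choose the first such site in a fixed ordering. Let $z\in r\partial D$ be a point within distance one of $\hat z$, chosen as a function of $\hat z$.

At this stage $|\U(\hat z)|\le C\delta N$. Next add $t\chi(\cdot/r)$, where the integer $t$ satisfies $|t|\le C\delta N$ and is chosen to make $|\U(\hat z)|\le2\gamma$. We still have $\U(0)=0$.

Let $\Gamma$ be the curve from $z$ to $0$ obtained by dilating the curve of Lemma~\ref{lem.geometry} by $r$, and let
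\[
 \varrho(x)\coloneqq\min\{\delta r,|x-z|,|x|\}\,.
\]
By \eqref{eq.curve}, we can fix $c_0$ so that $\Gamma_5$ avoids $rD\cup\Pi^c$. We check the hypothesis of Lemma~\ref{lem.channel}, with $C_0$ independent of $\delta$. Where $\varrho<\delta r$, compare $\U(x)$ with $\U(\hat z)$ or $\U(0)$, using regularity and the fact that the added functions are $C\lambda$-Lipschitz. Where $\varrho=\delta r$, the first bound in \eqref{eq.curve} gives $|\U|\le C\delta N+Cur^H\le C\lambda\varrho$. Finally, add the function $w$ from that lemma.

The total shift
\[
 \phi\coloneqq Nf(\cdot/r)+t\chi(\cdot/r)+w
\]
vanishes outside $\Pi$. It depends on $h$ only through the pair $(\hat z,t)$, which takes at most $r^C$ values.

\emph{Step 2.} We bound the norm of the shift. Split $w$ by smooth dyadic partitions of unity around $z$ and $0$. Each piece at a scale $s\le\delta r$ has support of volume at most $Cs^d$. The remaining piece is at scale $\delta r$, and its support has volume at most $C\delta^{-1}(\delta r)^d$. By \eqref{eq.bump} and $\lambda r^{1-H}=\sqrt N$,
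\[
 \|w\|\le Cu\log r+C\delta^{-1/2}\bigl(u+\delta^{1-H}\sqrt N\bigr)\,.
\]
Together with \eqref{eq.holder}, this yields
\begin{equation}\label{eq.cost}
 \|\phi\|\le\sqrt N\bigl(\|f\|+C\delta^{1/2-H}+o(1)\bigr)\,.
\end{equation}

\emph{Step 3.} We estimate the walk in the field $h+\phi$. On $rD$, the last two additions change the field by a constant. So the walk from $x_*$ still reaches $\hat z$, without leaving $rD$, with probability at least $cr^{-d}$.

Let $\Gamma'$ be the part of $\Gamma$ between its last visit to the Euclidean ball of radius $j$ around $z$ and its next visit to the ball of radius $j$ around $0$. From $\hat z$, a bounded number of prescribed steps leads to a site nearest to the start of $\Gamma'$. By Lemma~\ref{lem.channel}(c), the walk then reaches a site nearest to the end of $\Gamma'$ with probability at least $1/2$. A bounded number of further steps leads to the origin. Each prescribed step has probability at least $e^{-Cu}$. Hence
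\[
 P_{x_*}^{h+\phi}\bigl(\text{the walk hits $0$ before leaving }B(C_1r)\bigr)\ge e^{-o(N)}\,.
\]
By symmetry of the killed Green function, the expected number of visits to $x_*$ by the walk from $0$, before it leaves $B(C_1r)$, is at least
\begin{equation}\label{eq.gain}
 \frac{\pi(x_*)}{\pi(0)}e^{-o(N)}\ge\exp\bigl(N(U_f(p_*)-C\delta-o(1))\bigr)\,.
\end{equation}

\emph{Step 4.} We apply this at record times. Let $\tau_m$ be the hitting time of $\{x_1+x_2=m\}$, and let $\mathcal T_m$ be the time the walk then needs to leave $B(X_{\tau_m},C_1r)$. Let $\mathcal A_m$ be generated by the path up to $\tau_m$ and the values of $h$ at the sites of $\{x_1+x_2\le m\}$. The law of this part of the path depends only on these values. So the conditional law of $h$ given $\mathcal A_m$ is its conditional law given the field on the half-space.

Let $q_m\coloneqq\P(X_{\tau_m}\text{ is regular}\mid\mathcal A_m)$, and translate the construction above to $X_{\tau_m}$. For some value of $(\hat z,t)$, the event that $X_{\tau_m}$ is regular and this value is selected has conditional probability at least $r^{-C}q_m$. Apply Lemma~\ref{lem.shift} to this event and the corresponding shift. By \eqref{eq.cost} and \eqref{eq.gain},
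\begin{equation}\label{eq.onetrap}
 \E[\mathcal T_m\mid\mathcal A_m]\ge q_m^k\,e^{N(\kappa'-o(1))},\qquad
 \kappa'\coloneqq U_f(p_*)-C\delta-\frac{k}{2(k-1)}\bigl(\|f\|+C\delta^{1/2-H}\bigr)^2\,.
\end{equation}

\emph{Step 5.} We sum over records. Fix a small $\lambda$ and let $n$ be large. By Theorem~\ref{t.lln}, $\tau_m/m\to1/v(\lambda)$ almost surely, so $\sum_{m<n}\P(\tau_m<T_n)\ge n/2$. By \eqref{eq.regular} and Proposition~\ref{pro.range}, the expected number of sites visited before $T_n$ that are not regular is at most $r^Ce^{-cu^2+\sqrt N}n\le n/4$. Jensen's inequality therefore gives
\[
 \sum_{m<n}\E[q_m^k;\,\tau_m<T_n]\ge4^{-k}n\,.
\]
If $\tau_m<T_n$, then the interval $[\tau_m,\tau_m+\mathcal T_m)$ ends by time $T_{n+\lceil C_1r\rceil}$. Each time belongs to at most $Cr$ of these intervals. Hence \eqref{eq.onetrap} implies
\[
 Cr\,\E T_{n+\lceil C_1r\rceil}\ge4^{-k}n\,e^{N(\kappa'-o(1))}\,.
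\]
Let $n\to\infty$ and then $\lambda\downarrow0$. The lower limit in the proposition is at least $\kappa'$. Let $\delta\downarrow0$ and $k\to\infty$, use \eqref{eq.nearopt}, and let $\eps\downarrow0$.
\end{proof}

\section{Proofs of the main theorems}\label{sec.proofs}

The law of large numbers requires one more estimate, which says that the walk forgets its past while crossing a slab. Let $\cG_m$ be generated by the values $\xi_S(x)$ for all dyadic $S$ and all sites with $x_1\le m$. Let $\cF_m$ be generated by $\cG_m$ and the path up to $T_m$. For a given $n$, set
\[
 \Delta_m\coloneqq\bigl(T_{m+n}-T_m,\ X_{T_{m+n}}-X_{T_m}\bigr)\,.
\]

\begin{proposition}[Loss of memory]\label{pro.memory}
Let $H<1/2$ and $\lambda>0$. There is $c>0$ such that, for all large $n$ and all $0\le m\le n^3$,
\[
 \E\bigl|\E[\Delta_m\mid\cF_m]-\E\Delta_0\bigr|\le n^{1-c}\,.
\]
\end{proposition}

The proof is given in Section~\ref{sec.memory}. We note that \eqref{eq.uniform} and the moment bounds on $T_n$ give, for every $\eps>0$,
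\begin{equation}\label{eq.L2}
 \|\Delta_m\|_{L^2}\le C_\eps n^{1+\eps}\qquad(0\le m\le n^3)\,.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t.lln}]
Let $n^2\le k\le n^3$. Write $(T_k,X_{T_k})$ as the sum of $\Delta_{in}$ over $0\le i<\lfloor k/n\rfloor$, plus a remainder controlled by \eqref{eq.L2}. The variables $\Delta_{in}-\E[\Delta_{in}\mid\cF_{in}]$ are martingale differences. By \eqref{eq.L2} and Proposition~\ref{pro.memory},
\[
 \E\Bigl|\frac{(T_k,X_{T_k})}k-\frac{\E\Delta_0}n\Bigr|\le Cn^{-c}\,.
\]
For successive dyadic $n$ the intervals $[n^2,n^3]$ overlap. Hence $(T_k,X_{T_k})/k$ converges in $L^1$ to a deterministic limit, with error $O(k^{-c})$. The first component of the limit lies in $[1,\infty)$, and we call it $1/v(\lambda)$. By reflection symmetry, the second component is $e_1$.

By the Borel--Cantelli lemma, the convergence is almost sure along $k_i=i^p$ for a large integer $p$. Then $T_{k_{i+1}}-T_{k_i}=o(k_i)$. Since the steps have length one, $X_t/t\to v(\lambda)e_1$ almost surely.
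\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Propositions~\ref{pro.upper} and~\ref{pro.lower} give \eqref{eq.creep}, by the definition \eqref{eq.scales} of $N$. The bounds on $\kappa$ are in Lemma~\ref{lem.dual}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.pinned}]
Let $t$ be large, and set $\ell\coloneqq\lceil2\lambda^{-1}\log t\rceil$ and $u\coloneqq(\log t)^{1/3}$. If the origin is $(u,2\ell)$-regular, Lemma~\ref{lem.channel} applies to $\Gamma=[0,\ell e_1]$ and $\varrho(x)=\min\{|x|,\ell\}$. The resulting function $w$ vanishes on $\{x_1\le0\}$. By \eqref{eq.bump} and $H>1/2$,
\[
 \|w\|^2\le C\bigl(u^2\log^2\ell+\ell^{2-2H}\bigr)=o(\log t)\,.
\]
In the field $h+w$, a bounded number of prescribed steps followed by part (c) of the lemma brings the walk to $\ell e_1$ with probability at least $e^{-Cu}$. By parts (a) and (b) and the Dirichlet principle, an excursion from $\ell e_1$ leaves $\Gamma_3$ with probability at most $e^{Cu}t^{-2}$. So the walk stays in $B(2\ell)$ for $t$ steps with probability $t^{-o(1)}$.

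On $\{T_m<t\}$, let $q_m$ be the conditional probability that $X_{T_m}$ is $(u,2\ell)$-regular, given the path up to $T_m$ and the field at the sites of $\{x_1\le m\}$. By Lemma~\ref{lem.shift} with $k=2$, the walk stays in $B(X_{T_m},2\ell)$ for the next $t$ steps with conditional probability at least $q_m^2t^{-o(1)}$. This can happen for at most $2\ell+1$ indices $m$ with $T_m<t$. Hence
\[
 \sum_m\E[q_m^2;\,T_m<t]\le t^{o(1)}\,.
\]
Use $1\le q_m^2+2(1-q_m)$, and apply \eqref{eq.regular} with $\tau=t$, to obtain
\[
 \E\max_{i<t}X_i\cdot e_1\le\sum_m\P(T_m<t)\le Ct\exp\bigl(-c(\log t)^{2/3}\bigr)\,.
\]
The Borel--Cantelli lemma along dyadic $t$ gives $\limsup X_t\cdot e_1/t\le0$ almost surely. The matching lower bound follows from Lemma~\ref{lem.spectral}.
\end{proof}

\section{Loss of memory at record times}\label{sec.memory}

This section proves Proposition~\ref{pro.memory}. The explored half-space influences the increments of the field at distance $j$ by about $j^{H-1}$. This sequence is square-summable exactly when $H<1/2$, which allows two walks with different pasts to be coupled. Throughout, $\eta\coloneqq1-2H>0$.

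\subsection{Setup}

Decompose the increments of the field as
\[
 \nabla h=\omega_m^{\rm old}+\omega_m^{\rm new},\qquad\omega_m^{\rm old}\coloneqq\E[\nabla h\mid\cG_m]\,,
\]
and decompose each $\xi_S$ in the same way. The quenched law of the path up to $T_m$ is $\cG_m$-measurable. Therefore the new parts, seen from $X_{T_m}$, are independent of $\cF_m$, and by stationarity their law does not depend on $m$.

The old part of $\xi_S$ vanishes where $x_1>m+S$. Since conditional expectation reduces variances, \eqref{eq.variances} gives
\[
 \E|\omega_m^{\rm old}(x)|^2\le C\bigl(1+(x_1-m)_+\bigr)^{-1-\eta}\,.
\]
So, with probability at least $1-1/n$,
\begin{equation}\label{eq.old}
 |\omega_m^{\rm old}(x)|^2\le C(\log n)\bigl(1+(x_1-m)_+\bigr)^{-1-\eta}\qquad\text{for all }0\le m\le2n^3,\ x\in B(n^4)\,.
\end{equation}

We compare walks by relative entropy. If two fields have increments $\omega$ and $\omega'$, then by Hoeffding's lemma the relative entropy of their one-step laws at $x$ is at most $C|\omega(x)-\omega'(x)|^2$. Let $P$ and $P'$ be the laws of the two walks, started at the same site and stopped at a bounded stopping time $\sigma$. The chain rule gives
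\begin{equation}\label{eq.entropy}
 \operatorname{Ent}(P\,|\,P')\le C\int\sum_{i<\sigma}|\omega-\omega'|^2(X_i)\,dP\,.
\end{equation}

\subsection{The coupling}

\begin{proof}[Proof of Proposition~\ref{pro.memory}]
Let $s\coloneqq\lfloor n^{1/4}\rfloor$, and fix a small $\eps>0$. We couple two systems, each consisting of fields and a walk. The first is the given one, continued from $\cF_m$. The second starts at the origin from an independent sample of the data generating $\cG_0$.

\emph{Step 1.} We define a trial. Translate each system so that its walk is at the origin. Sample one copy of the new parts, and use it in both systems. Given the two fields, run the walks until they reach $\{x_1=s\}$, with a maximal coupling of their hitting points. The trial succeeds if these points coincide.

This procedure uses the fields only on $\{x_1\le s\}$. The data revealed in one system during the trial are determined by the earlier history and the data revealed in the other, apart from independent randomness. Thus, given the joint history, the unrevealed fields of each system have their usual conditional law. After a failure, we discard them and start a new trial. After a success, we keep the common new parts. In either case each system has the correct law. Moreover, the second system is independent of $\cF_m$.

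\emph{Step 2.} We show that a trial succeeds with conditional probability at least $n^{-o(1)}$, provided both old parts obey the bound in \eqref{eq.old} on the cube $B(n)$ around the current position.

Add an independent copy of $\omega_0^{\rm old}$ to the common new part. The result $\omega^*$ has the law of $\nabla h$. Let $j\coloneqq\lceil(\log n)^{1/4}\rceil$ and $\beta\coloneqq1/(1+\eta/2)$. Start a walk at $je_1$, and let $\sigma$ be the first time $t$ at which it reaches $\{x_1=s\}$ or violates
\begin{equation}\label{eq.advance}
 X_t\cdot e_1\ge\tfrac12(j+t^\beta)\,.
\end{equation}
Then $\sigma\le n/2$. Let $P^*$, $P^1$ and $P^2$ be the laws of the stopped path in $\omega^*$ and in the two systems.

By \eqref{eq.ballistic}, the annealed probability in $\omega^*$ of ever violating \eqref{eq.advance} tends to zero as $j\to\infty$. Thus, with probability at least $1/2$ over the newly sampled fields, three things hold. The $P^*$-probability of a violation is at most $1/10$; the independent old part obeys \eqref{eq.old}; and the new part is at most $C\sqrt{\log n}$ at the sites of $[0,je_1]$. On this event, \eqref{eq.entropy} gives
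\[
 \operatorname{Ent}(P^*\,|\,P^i)\le C\log n\sum_{t\ge0}(j+t^\beta)^{-1-\eta}\le Cj^{-\eta/2}\log n=o(\log n)\qquad(i=1,2)\,.
\]
The $P^*$-mean of the positive part of $\log(dP^*/dP^i)$ exceeds this entropy by at most one. By Markov's inequality, there is a set of paths reaching $\{x_1=s\}$, of $P^*$-probability at least $7/10$, on which both $P^i\ge n^{-o(1)}P^*$.

In each system, the first $j$ steps from the origin all equal $e_1$ with probability at least $\exp(-Cj\sqrt{\log n})=n^{-o(1)}$. Hence the two hitting distributions have a common part of mass $n^{-o(1)}$, as claimed.

By \eqref{eq.uniform} and \eqref{eq.old}, the proviso holds at each of the first $s$ trials, except with probability $C/n$. So one of these trials succeeds, except with probability $C/n$.

\emph{Step 3.} We continue after a success. In the coordinates of the successful trial, both walks are at the same site of $\{x_1=s\}$, and the two fields differ only through their old parts. Couple the walks maximally until they have advanced $n$ levels from their original starting levels.

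To bound the probability that they separate, stop the path if it violates $X_t\cdot e_1\ge s+n^{-\eps}t-n^\eps$, where $t$ is counted from the success. By \eqref{eq.uniform}, the first walk is stopped in this way with probability at most $1/n$. The stopped path has at most $2n^{1+\eps}$ steps. On the event \eqref{eq.old} for both systems, the relative entropy of the stopped laws is at most
\[
 C\log n\sum_{t\ge0}\bigl(s/2+n^{-\eps}t\bigr)^{-1-\eta}\le Cn^{2\eps}s^{-\eta}\,.
\]
By Pinsker's inequality, the walks separate with probability at most $Cn^\eps s^{-\eta/2}$.

\emph{Step 4.} We conclude. Let $\Delta_0'$ be the increment of the second system. Outside an event of probability $Cn^{\eps-\eta/8}$, the two walks make identical steps after advancing at most $s^2\le\sqrt n$ levels. By \eqref{eq.uniform}, each needs at most $2n^{1/2+\eps}$ steps to advance that far, so $|\Delta_m-\Delta_0'|\le Cn^{1/2+\eps}$. On the exceptional event, use \eqref{eq.L2} and the Cauchy--Schwarz inequality. Since $\Delta_0'$ is independent of $\cF_m$ and has the law of $\Delta_0$,
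\[
 \E\bigl|\E[\Delta_m\mid\cF_m]-\E\Delta_0\bigr|\le\E|\Delta_m-\Delta_0'|\le Cn^{1/2+\eps}+Cn^{1+2\eps-\eta/16}\,.
\]
Choosing $\eps$ small completes the proof.
\end{proof}

\end{document}
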